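# Fusion rules are polyhedral exactly in types A and C

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bégin, Cummins and Mathieu conjectured that the fusion coefficients attached to any simple Lie algebra count the integer solutions of a finite system of homogeneous linear inequalities. We show that this holds if and only if the Lie algebra has type A or C. Type A is a recent theorem of Fei. We prove the conjecture in type C and disprove it in every remaining type. We also obtain toric degenerations of the moduli spaces of parabolic symplectic bundles in every rank and genus.

## 1. Introduction

Let $\mathfrak g$ be a simple complex Lie algebra with weight lattice $P$ and highest root $\theta$. The fusion coefficient $N_k(\lambda,\mu;\nu)$ is the dimension of the space of level $k$ conformal blocks on the three-pointed sphere with weights $\lambda,\mu,\nu^*$. We set it to zero unless all three weights are dominant of level at most $k$, where the level of $\lambda$ is $\langle\lambda,\theta^\vee\rangle$. The direct sum of all these spaces is a commutative algebra $R$, graded by $(\lambda,\mu,\nu,k)$ [M1].

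A **polyhedral rule** consists of a lattice $M$, a rational polyhedral cone $\mathcal C\subset M_{\mathbb R}$ and a linear map $\pi:M\to P^3\times\mathbb Z$ such that
$$N_k(\lambda,\mu;\nu)=\#\{x\in\mathcal C\cap M:\ \pi(x)=(\lambda,\mu,\nu,k)\}.$$
It is a **fusion basis** if the inequalities not involving $k$ give such a rule for tensor product multiplicities.

Tensor product multiplicities have polyhedral rules in all types [BZ]. The "fundamental conjecture" of Bégin, Cummins and Mathieu [BCM, §3] states that a fusion basis always exists. Its geometric counterpart comes from Manon [M1, Remark 4.4]: a graded toric degeneration of $R$ would give toric degenerations of moduli of principal bundles in all genera.

**Previous results.** The case $\mathfrak{sl}_2$ is classical. For $\mathfrak{sl}_3$ see [KMSW, M2]. Explicit systems for $\mathfrak{sl}_4$ and $\mathfrak{sp}_4$ were proposed in [BCM]. For $\mathfrak{sl}_n$, François and Tarrago [FT] gave a count by a finite union of polytopes. The strongest result is that of Fei [F], who uses theta bases and Laurent phenomenon algebras to obtain cones, lattice-point formulas and toric degenerations for every $\mathfrak{sl}_n$. To my knowledge the other cases were open.

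**Theorem 1.** *The following are equivalent.*

* (a) *$\mathfrak g$ is isomorphic to some $\mathfrak{sl}_n$ or $\mathfrak{sp}_{2n}$.*
* (b) *$\mathfrak g$ has a fusion basis.*
* (c) *$\mathfrak g$ has a polyhedral rule.*
* (d) *$R$ has a flat graded degeneration to the algebra of a normal affine semigroup, graded by a homomorphism to $P^3\times\mathbb Z$.*

*When these hold, the fusion basis can be chosen so that each inequality involving $k$ has the form $k\ge$ (an integral linear form in the other variables).*

The negative half comes from an exact formula.

**Theorem 2.** *Let $\mathfrak g$ have type $B_n$ $(n\ge3)$, $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$. There are $k$ and dominant weights $\lambda,\mu,\nu$ of level at most $k$ such that, for all $t\ge1$,*
$$N_{tk}(t\lambda,t\mu;t\nu)=h(t):=\frac{2t+1+3(-1)^t}{4}.$$

Theorem 2 and the type C case of Theorem 1 are new, as is Corollary 10 on higher genus. The type A case is Fei's; our proof covers it at no extra cost. We construct the cone and prove that it is polyhedral, but do not list its facets in closed form.

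**Method.** The starting point is the idea of Hurtubise and Jeffrey [HJ]: assemble the parabolic moduli spaces for *all* weights into one master space with a torus action, and glue such spaces by torus quotients. For $SU(2)$ and three points their master space is $\mathbb P^3$, and its moment tetrahedron is the fusion rule.

In general the master space $\operatorname{Proj}R$ is not toric. We show that a single suitable element of $R$, in a degree near the ray through $(2\rho,2\rho,2\rho,2h^\vee)$, forces a toric degeneration for all weights at once (§3). In types A and C this element comes from the permutation $(1,3,5,\dots,6,4,2)$ (§4). In the other types, one torus quotient of the master space is a line with three orbifold points, which no interval can model (§5).

## 2. The master space

Let $G$ be the simply connected group of $\mathfrak g$, of rank $r$. Fix a maximal torus $T$, opposite maximal unipotent subgroups $U,U^-$, simple roots $\alpha_1,\dots,\alpha_r$ and Chevalley generators $e_i,f_i$. Put
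$$\alpha_0=-\theta,\qquad f_0=e_\theta,\qquad y_i(s)=\exp(sf_i)\quad(0\le i\le r).$$
We encode a pair $(\lambda,k)$ by $\hat\lambda=(\lambda_0,\dots,\lambda_r)\in\mathbb Z^{r+1}$, where $\lambda_0=k-\langle\lambda,\theta^\vee\rangle$ and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ for $i\ge1$.

Let $Y=G/U$. Then $\mathbb C[Y]=\bigoplus_\mu A_\mu$, where $A_\mu=V_\mu^*$ and $\phi\in A_\mu$ is regarded as the function $g\mapsto\phi(gv_\mu)$. For $\phi\ne0$ define
$$\varepsilon_i(\phi)=\deg_s\phi(y_i(s)g)=\max\{m:\phi\circ f_i^m\neq0\},$$
where $g$ is generic. Each $\varepsilon_i$ is additive on products. The next lemma is a standard description of three-point blocks.

**Lemma 3.** *Let $\hat\lambda\in\mathbb Z_{\ge0}^{r+1}$, let $\mu$ be dominant, and let $\nu\in P$. The piece of $R$ of degree $(\lambda,\mu,\nu,k)$ is isomorphic to the space of $\phi\in A_\mu$ that are supported on the weight space $V_\mu(\nu-\lambda)$ and satisfy $\varepsilon_i(\phi)\le\lambda_i$ for $0\le i\le r$. These isomorphisms respect products.*

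*Proof.* If such a $\phi$ is nonzero, $\mathfrak{sl}_2$-theory gives $\langle\nu-\lambda,\alpha_i^\vee\rangle\ge-\lambda_i$ for all $i$. Hence $\nu$ is dominant of level at most $k$. Assume this from now on.

By [PRV], the map $\varphi\mapsto\phi=\varphi(v_\lambda,\cdot,v_{-\nu})$ identifies the invariant forms on $V_\lambda\otimes V_\mu\otimes V_{\nu^*}$ with the $\phi$ supported on $V_\mu(\nu-\lambda)$ that satisfy the conditions for $i\ge1$. The lowest vector $v_{-\nu}$ generates $V_{\nu^*}$ under $U$, and $U$ fixes $v_\lambda$ and commutes with $e_\theta$. So the condition for $i=0$ is equivalent to
$$\varphi(v_\lambda,\ e_\theta^{\lambda_0+1}\,\cdot\,,\ \cdot)=0.\tag{1}$$
Since $e_\theta v_\lambda=0$, condition (1) is symmetric in the last two factors. A nonzero solution therefore also forces $\mu$ to have level at most $k$.

Finally, (1) is the condition defining conformal blocks, by [B, (1.6) and Proposition 2.3] with the points at $\infty,1,0$. Their product is the Cartan product of invariant forms [M1, §2], which corresponds to the product of the functions $\phi$. ∎

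## 3. A criterion valid in all types

### Leading exponents

Fix a reduced word $(i_1,\dots,i_d)$ for the longest element of the Weyl group $W$. The map
$$(z_1,\dots,z_d,h)\longmapsto y_{i_1}(z_1)\cdots y_{i_d}(z_d)\,hU$$
is an open embedding $\mathbb G_m^d\times T\to Y$ [FZ, Theorem 1.2]. Write $X^m$, for $m\in M_0=\mathbb Z^d\times P$, for the characters of this torus.

For $0\ne\phi\in A_\mu$, let $\operatorname{in}\phi=(a,\mu)$, where $z^a$ is the largest monomial of $\phi$ in the lexicographic order with $z_1>\dots>z_d$. These are the string parameters [Ka]. By [L, BZ], they are exactly the lattice points of a full-dimensional rational polyhedral cone $\mathcal C_0\subset(M_0)_{\mathbb R}$, the weighted string cone.

Put $M=M_0\times\mathbb Z^{r+1}$, and let $\tau_0,\dots,\tau_r$ be the basis of the second factor. Define
$$S=\{(\operatorname{in}\phi,\hat\lambda):\ 0\ne\phi\in A_\mu\text{ for some }\mu,\ \ \varepsilon_i(\phi)\le\lambda_i\text{ for all }i\}.$$
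This semigroup contains every $\tau_i$ and projects onto $\mathcal C_0\cap M_0$, so it generates $M$. Let $\mathcal C$ be the closed convex cone it spans.

A finite-dimensional space of polynomials has as many leading exponents as its dimension. Hence Lemma 3 gives
$$N_k(\lambda,\mu;\nu)=\#\Big\{a:\ (a,\mu,\hat\lambda)\in S,\ \ \nu=\lambda+\mu-\sum_j a_j\alpha_{i_j}\Big\}.\tag{2}$$
The question is whether $\mathcal C$ is rational polyhedral and $S=\mathcal C\cap M$.

For $\gamma\in W\rho$, let $p_\gamma\in A_\rho$ be a nonzero functional supported on the weight $\gamma$. Then
$$\varepsilon_i(p_\gamma)=\max(0,-\langle\gamma,\alpha_i^\vee\rangle).\tag{3}$$
When this is positive, the top coefficient of $p_\gamma(y_i(s)g)$ is a nonzero multiple of $p_{s_i\gamma}(g)$. This gives the following rule.

**Sorting rule.** Start with $\gamma$. At step $j$, let $\gamma'$ be the current weight and record $a_j=\max(0,-\langle\gamma',\alpha_{i_j}^\vee\rangle)$. If $a_j>0$, replace $\gamma'$ by $s_{i_j}\gamma'$. Then $\operatorname{in}p_\gamma=(a,\rho)$.

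Here we use a standard fact. Sorting along a reduced word for the longest element of a standard parabolic subgroup $W'$ produces the $W'$-dominant element of $W'\gamma$. In particular the full process ends at $\rho$, so the last top coefficient is nonzero on $T$.

### The volume form

The variety $Y$ has a nowhere vanishing $G$-invariant top form $\Omega$. Put
$$\kappa_0=\operatorname{in}(p_\rho p_{-\rho}),\qquad \kappa=(\kappa_0,2,\dots,2)\in M.$$

**Lemma 4.** *After rescaling, $\Omega=X^{\kappa_0}\,d\log X$, where $d\log X$ is the invariant top form of the torus chart.*

*Proof.* On $U^-\times T$ we have $\Omega=e^{2\rho}(h)\,du\,dh$, with $du$ and $dh$ invariant forms. Put $w_j=s_{i_j}\cdots s_{i_1}$ and $b_j=\langle w_{j-1}\rho,\alpha_{i_j}^\vee\rangle>0$. The sorting rule gives $\kappa_0=(b,2\rho)$.

The Jacobian $du/dz$ is a monomial, because the chart is an open embedding. It therefore suffices to show that $\prod z_j^{b_j-1}$ occurs in it.

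The Jacobian is the element $\eta_d\in\Lambda^d\mathfrak n^-$ defined by
$$\eta_0=1,\qquad \eta_j=\big(y_{i_j}(-z_j)\,\eta_{j-1}\big)\wedge f_{i_j}.$$
Let $\zeta_j$ be the wedge of the negative root vectors $f_\beta$ with $\beta>0$ and $w_j^{-1}\beta<0$. It has weight $w_j\rho-\rho$.

The vector $\zeta_{j-1}$ lies in the exterior algebra on the $f_\beta$ with $\beta\ne\alpha_{i_j}$, which is a module for the $\mathfrak{sl}_2$ of $\alpha_{i_j}$. It is killed by $e_{i_j}$, because $\Lambda\mathfrak n^-$ has character $e^{-\rho}\operatorname{ch}V_\rho$ and $|w_{j-1}\rho+\alpha_{i_j}|>|\rho|$. Its $\mathfrak{sl}_2$-weight is $b_j-1$.

So $f_{i_j}^{\,b_j-1}\zeta_{j-1}$ is a nonzero multiple of $s_{i_j}\zeta_{j-1}$, whose wedge with $f_{i_j}$ is a nonzero multiple of $\zeta_j$. By induction, the coefficient of $\prod_{l\le j}z_l^{b_l-1}$ in $\eta_j$ is a nonzero multiple of $\zeta_j$. ∎

### Reduction modulo $p$

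**Proposition 5.** *If $x\in M\cap\operatorname{int}\mathcal C$, then $x-\kappa\in S$.*

*Proof.* Write $x=(m,x_0,\dots,x_r)$ with $m\in M_0$. Use the Chevalley forms of all objects over $\mathbb Z$. For large primes $p$, the chart remains an open embedding over $\mathbb F_p$ and Lemma 4 remains true. In characteristic $p$ we define $\varepsilon_i$ as the degree in $s$.

*Step 1: a function of large degree.* Choose a finitely generated subsemigroup $S'\subset S$ that generates $M$ and whose cone $\mathcal C'$ contains $x$ in its interior. Then $S'$ contains a translate of $\mathcal C'\cap M$ [Kh]. Hence $px-\kappa\in S'$ for all large $p$.

Represent the generators of $S'$ by functions defined over $\mathbb Z$, and take $p$ prime to their leading coefficients. A product of these functions reduces to a regular function $\phi$ on $Y_{\mathbb F_p}$ with
$$\operatorname{in}\phi=pm-\kappa_0,\qquad \varepsilon_i(\phi)\le px_i-2.$$

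*Step 2: the Cartier operator.* The Cartier operator $\operatorname{Car}$ on top forms is additive and $p^{-1}$-linear, and it preserves regular forms on a smooth variety [BK, §1.3]. In any birational coordinates $X$, it sends $X^n\,d\log X$ to $X^{n/p}\,d\log X$ if $p$ divides $n$, and to zero otherwise.

Define a regular function $\psi$ on $Y_{\mathbb F_p}$ by $\operatorname{Car}(\phi\Omega)=\psi\Omega$. By Lemma 4, if $\phi X^{\kappa_0}=\sum c_nX^n$, then $\psi X^{\kappa_0}=\sum c_{pn}X^n$. So all monomials of $\psi$ have the same $P$-component, and
$$\operatorname{in}\psi=m-\kappa_0.$$

Now fix $i\in\{0,\dots,r\}$. A Weyl translate of the big cell of $Y$ is a product $\mathbb A^1\times Z$ on which $y_i$ translates the first coordinate $s$. By invariance, $\Omega=ds\wedge\eta$ for a top form $\eta$ on $Z$.

Write $\phi=\sum_j\phi_js^j$ with $\phi_j$ functions on $Z$. The Cartier operator kills $\phi_js^j\,ds\wedge\eta$ unless $p\mid j+1$, and in that case the image has degree $(j+1)/p-1$ in $s$. Hence
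$$\varepsilon_i(\psi)+1\le\frac{\varepsilon_i(\phi)+1}{p}<x_i,$$
which gives $\varepsilon_i(\psi)\le x_i-2$.

*Step 3: return to characteristic zero.* Write $x-\kappa=(a,\mu,\hat\lambda)$. This point does not depend on $p$. For large $p$ we have $A_\mu(\mathbb F_p)=A_\mu(\mathbb Z)\otimes\mathbb F_p$.

Consider the linear equations on $A_\mu$ expressing that $\varepsilon_i\le\lambda_i$ for all $i$ and that all coefficients above $z^a$ vanish. A solution with leading exponent $a$ exists exactly when adjoining the equation "the coefficient of $z^a$ vanishes" raises the rank. These are fixed integer matrices, so their ranks over $\mathbb C$ equal their ranks over $\mathbb F_p$ for large $p$. The existence of $\psi$ thus gives $x-\kappa\in S$. ∎

### Polyhedrality

The next lemma is related in spirit to the finite generation theorem for split F-regular monoid algebras in [DST].

**Lemma 6.** *Let $\mathcal K\subset M_{\mathbb R}$ be a closed convex cone and let $\kappa\in M\cap\operatorname{int}\mathcal K$. Suppose $M\cap\operatorname{int}\mathcal K\subset\kappa+\mathcal K$. Then $\mathcal K$ is cut out by finitely many inequalities $\ell\ge0$, with $\ell$ integral and $\ell(\kappa)=1$.*

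*Proof.* The cone is the intersection of its supporting half-spaces at those boundary points where the supporting hyperplane is unique [R, Theorem 18.8]. Let $x$ be such a point and $\ell\ge0$ its half-space, normalized by $\ell(\kappa)=1$.

Take $u\in M$ with $\ell(u)>0$. The ray $x+\mathbb R_{>0}u$ meets $\operatorname{int}\mathcal K$, since otherwise separation would give a second supporting hyperplane at $x$. So there is a ball $D$ about $0$ with $u+qx+D\subset\operatorname{int}\mathcal K$ for all large $q$.

By Dirichlet's approximation theorem there are $q_j\to\infty$ and $v_j\in M$ with $v_j-q_jx\to0$. For large $j$, the point $u+v_j$ is an interior lattice point, so $\ell(u+v_j)\ge1$. Since $\ell(v_j)\to0$, we obtain $\ell(u)\ge1$.

Thus the group $\ell(M)$ contains $1$ and misses $(0,1)$, so it equals $\mathbb Z$. The normalized supporting functionals form a bounded set because $\kappa$ is interior. Only finitely many of them are integral. ∎

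**Proposition 7.** *Suppose there are an integer $c\ge1$ and a function $\phi$ with $\operatorname{in}\phi=c\kappa_0$ and $\varepsilon_i(\phi)<2c$ for $0\le i\le r$. Then $S=\mathcal C\cap M$, and $\mathcal C$ is cut out by finitely many integral inequalities $\ell\ge0$ with $\ell(\kappa)=1$.*

*Proof.* We first show that $\kappa_0\in\operatorname{int}\mathcal C_0$. The fibre of $\mathcal C_0$ over $2\rho$ is a rational polytope with Ehrhart function $\dim V_{2t\rho}=(2t+1)^d$. By Ehrhart–Macdonald reciprocity it has an interior lattice point $q$. Since $2\rho$ is regular, $q\in\operatorname{int}\mathcal C_0$.

Some interior point of $\mathcal C$ lies over $q$. By adding nonnegative multiples of the $\tau_i$ we may take it to be a lattice point. Proposition 5 then shows that $q-\kappa_0$ is the leading exponent of an element of $A_0=\mathbb C$. Hence $\kappa_0=q$.

The hypothesis says that $c\kappa-\sum_i\tau_i\in S$. In particular $\kappa\in\mathcal C$. Let $\ell\ge0$ on $\mathcal C$ with $\ell(\kappa)=0$. Then $\ell(\tau_i)=0$ for all $i$. So $\ell$ descends to a nonnegative functional on $\mathcal C_0$ that vanishes at $\kappa_0$, and therefore $\ell=0$.

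This proves that $\kappa\in\operatorname{int}\mathcal C$. Proposition 5 and Lemma 6 now give the inequalities. Finally, if $x\in\mathcal C\cap M$, then $x+\kappa$ is interior, so $x\in S$ by Proposition 5. ∎

## 4. Types A and C

Let $\mathfrak g=\mathfrak{sl}_n$ or $\mathfrak{sp}_{2n}$, with $n\ge2$. Write weights as vectors $(x_1,\dots,x_n)$, modulo constant vectors in type A. Then $\rho=(n,n-1,\dots,1)$, and $\langle x,\alpha_i^\vee\rangle=x_i-x_{i+1}$ for $1\le i<n$. The remaining coroots are as follows.

* In type A, $\langle x,\theta^\vee\rangle=x_1-x_n$.
* In type C, $\langle x,\theta^\vee\rangle=x_1$ and $\langle x,\alpha_n^\vee\rangle=x_n$.

List the odd numbers in $\{1,\dots,n\}$ in increasing order, followed by the even ones in decreasing order:
$$\gamma=(1,3,5,\dots,6,4,2)\in W\rho.$$
Put $F=p_\rho p_{-\rho}$, $F'=p_\gamma p_{-\gamma}$ and $c=\langle\rho,\theta^\vee\rangle$. In both types, (3) gives
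$$\varepsilon_0(F)=c,\quad \varepsilon_i(F)=1,\qquad \varepsilon_0(F')=1,\quad \varepsilon_i(F')\le2\qquad(i\ge1).\tag{4}$$

**Lemma 8.** *There is a reduced word for which $\operatorname{in}F'=\operatorname{in}F$.*

*Proof.* Let $I_m$ be the set of positions of the $m$ largest entries of $\gamma$. These sets are nested intervals. So the groups $W_m=\operatorname{Sym}(I_m)$ form a chain of standard parabolic subgroups, starting with $W_1=1$. In type C, append $W_{n+1}=W$.

Choose a reduced word that has, for every $m$, a prefix representing the longest element of $W_m$. Call the letters between the prefixes for $W_{m-1}$ and $W_m$ the $m$-th block.

Apply the sorting rule to a weight $\delta$. At the start of the $m$-th block, the current weight is the $W_{m-1}$-dominant element of $W_{m-1}\delta$. The block uses only reflections of $W_m$. So the exponents recorded in it depend only on the $W_{m-1}$-orbit of the restriction of $\delta$ to the coroots of $W_m$. It suffices to show that this orbit is the same for $\gamma$ as for one of $\pm\rho$, since $-\gamma$ then matches the other.

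For $m\le n$, the entries of $\gamma$ on $I_m$ are consecutive integers. The smallest is at the position $I_m\setminus I_{m-1}$, which is an end of $I_m$. Up to a constant and a permutation of $I_{m-1}$, the restriction $\gamma|_{I_m}$ therefore equals $\rho|_{I_m}$ if this is the right end, and $-\rho|_{I_m}$ if it is the left end. For the last block in type C, we have $\gamma\in W_n\rho$. ∎

**Proof of (a) ⇒ (b).** Use this word and put $\phi=F\,(F')^{c-1}$. Then $\operatorname{in}\phi=c\kappa_0$, and (4) gives $\varepsilon_i(\phi)\le2c-1$ for all $0\le i\le r$. By Proposition 7 and (2), the cone $\mathcal C$ is a polyhedral rule.

The function $F'$ shows that $\kappa-\tau_0\in S$. Each defining functional $\ell$ is integral with $\ell(\kappa)=1$, so $\ell(\tau_0)\in\{0,1\}$. In the coordinates $(a,\mu,\lambda,k)$, the number $\ell(\tau_0)$ is the coefficient of $k$. This proves the last sentence of Theorem 1.

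Every triple $(a,\mu,\lambda)$ satisfies the inequalities involving $k$ once $k$ is large. For large $k$, the coefficient $N_k$ is the tensor product multiplicity. So the other inequalities count tensor product multiplicities, and we have a fusion basis. ∎

## 5. All other types

For a long root $\beta$, let $H_\beta$ be the centralizer of $\beta^\vee(-1)$ in $G$. It is connected because $G$ is simply connected. Its roots are $\pm\beta$ together with the roots orthogonal to $\beta$. All the groups $H_\beta$ are conjugate under $W$.

The adjoint action on the ideal $\mathfrak{sl}_2(\beta)$ gives a surjection $H_\beta\to SO_3$. Let $E_t$ be the pullback of the irreducible $SO_3$-module of dimension $2t+1$. It is self-dual, with highest weight $t\beta$.

The next proof uses the classical comparison of large representations with the principal series.

**Lemma 9.** *Let $G$ have type $G_2$, $B_3$ or $D_4$, and put $K=H_\beta$. There is $m\ge1$ such that, for all $t\ge1$, the multiplicity of $E_t$ in $V_{2tm\rho}|_K$ is $h(t)$.*

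*Proof.* Let $\vartheta$ be conjugation by $\beta^\vee(-1)$. In the three cases its fixed algebra $\mathfrak k$ is $\mathfrak{sl}_2^2$, $\mathfrak{sl}_2^3$ and $\mathfrak{sl}_2^4$. By Cartan's classification, $\vartheta$ is the complexified Cartan involution of the split real form $G_{2(2)}$, $\mathfrak{so}(4,3)$ or $\mathfrak{so}(4,4)$. So it acts by inversion on some maximal torus $T'$.

Take a Borel subgroup $B'=T'U'$, and use it in this proof to define the spaces $A_\mu$. Since $\vartheta(B')$ is opposite to $B'$, the group $\Gamma=K\cap B'$ is the 2-torsion subgroup of $T'$.

*The open orbit.* Put $g^*=\vartheta(g)^{-1}$, and let $\sigma(g)$ be the coefficient of $v_\rho$ in $g^*g\,v_\rho$. Then $\sigma\in A_{2\rho}$ is $K$-invariant and equals $1$ on $K$.

If $\sigma(g)\ne0$, then $g^*g$ lies in the big cell. Uniqueness of its Gauss decomposition gives $g^*g=u^*a^2u$ with $u\in U'$ and $a\in T'$. Hence $g\in Kau$. So the open set $\{\sigma\ne0\}\subset G/B'$ is the single orbit $K/\Gamma$, and we have an increasing union of $K$-modules
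$$\mathbb C[K/\Gamma]=\bigcup_{m\ge0}\sigma^{-m}A_{2m\rho}.\tag{5}$$

*Its multiplicities.* In these three root systems every root has odd pairing with some coroot. So no root is trivial on $\Gamma$, and $\mathfrak k^\Gamma=\mathfrak k\cap\mathfrak t'=0$. The image of $\Gamma$ in $SO_3$ is thus an elementary abelian 2-group with no fixed vector in the three-dimensional representation. It must be the Klein four-group.

An involution in $SO_3$ has trace $(-1)^t$ on $E_t$. By Frobenius reciprocity, $E_t$ occurs in $\mathbb C[K/\Gamma]$ with multiplicity
$$\dim E_t^\Gamma=\tfrac14\big(2t+1+3(-1)^t\big)=h(t).$$

*Uniformity in $t$.* Let $\mathcal B_t\subset\mathbb C[K/\Gamma]$ be the space of highest weight vectors of type $E_t$. The ring $\bigoplus_t\mathcal B_t$ is the ring of $\Gamma$-invariants in $\bigoplus_t\operatorname{Sym}^{2t}\mathbb C^2$, so it is finitely generated.

By (5), there is an $m$ such that finitely many homogeneous generators of positive degree all lie in $\sigma^{-m}A_{2m\rho}$. Every element of $\mathcal B_t$ is a linear combination of products of at most $t$ generators. Hence $\mathcal B_t\subset\sigma^{-tm}A_{2tm\rho}$ for all $t$. So $E_t$ has multiplicity $h(t)$ in $A_{2tm\rho}$, and also in its dual. ∎

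**Proof of Theorem 2.**

*Step 1: pass to a Levi subgroup.* The Dynkin diagram of $\mathfrak g$ has a subdiagram of type $G_2$, $B_3$ or $D_4$ whose long roots are long in $\mathfrak g$. Let $L$ be the corresponding Levi subgroup and $\beta$ its highest root. The derived group of $L$ is simply connected, so Lemma 9 gives an integer $m$ for it. Put
$$\mu=2m\rho,\qquad \delta=\mu-2m\rho_L+\beta.$$

The weight spaces of $V_{t\mu}$ whose weights are congruent to $t\mu$ modulo the root lattice of $L$ form the irreducible $L$-module of highest weight $t\mu$. This module is killed by all positive root vectors outside $L$, and it contains the weight space of $t\delta$.

So a vector of weight $t\delta$ is a highest weight vector for $H_\beta$ exactly when it is one for $H_\beta\cap L$. By Lemma 9, the $H_\beta$-module of highest weight $t\delta$ occurs $h(t)$ times in $V_{t\mu}$.

*Step 2: realize branching as fusion.* There is a unique simple root $\alpha_j$ not orthogonal to $\theta$. The roots $\alpha_i$ with $0\le i\le r$ and $i\ne j$ form a simple system for $H_\theta$. Conjugating by $W$, we obtain a weight $\delta'$ such that the $H_\theta$-module of highest weight $t\delta'$ occurs $h(t)$ times in $V_{t\mu}$.

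Define $(\lambda,k)$ by $\lambda_i=0$ for $i\ne j$, and $\lambda_j=\max_\alpha\langle\mu,\alpha^\vee\rangle$, the maximum being over all roots. Put $\nu=\lambda+\delta'$, and apply Lemma 3 to $t(\lambda,\mu,\nu,k)$.

The condition at $j$ holds automatically. The other conditions say that $\phi$ kills $f_iV_{t\mu}$ for all $i\ne j$. So $N_{tk}(t\lambda,t\mu;t\nu)$ is the dimension of the $t\delta'$ weight space of $V_{t\mu}/\sum_{i\ne j}f_iV_{t\mu}$. This is the branching multiplicity $h(t)$. Since $h(2)\ne0$, the three weights are dominant of level at most $k$. ∎

**Proof of (c) ⇒ (a).** Suppose $\mathfrak g$ is as in Theorem 2 and has a polyhedral rule $(M,\mathcal C,\pi)$. Let $S_t$ be the set of points of $\mathcal C\cap M$ over $t(\lambda,\mu,\nu,k)$. Then
$$S_1=\varnothing,\qquad S_2=\{x,y\},\qquad S_3=\{z\},\qquad |S_6|=4,$$
with $x\ne y$. The four points $3x,\ 2x+y,\ x+2y,\ 3y$ are distinct and lie in $S_6$, so $2z$ is one of them.

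Exchanging $x$ and $y$ if necessary, we have $2z=2x+w$ with $w\in\{x,y\}$. Then $z-x=w/2$ lies in both $M$ and $\mathcal C$. It belongs to $S_1$, a contradiction. ∎

## 6. Degeneration and gluing

**End of the proof of Theorem 1.** The implication (b) ⇒ (c) is immediate. Also (d) ⇒ (c), because a flat graded degeneration preserves the dimensions of the graded pieces, and a normal affine semigroup is the set of lattice points in a rational polyhedral cone.

For (a) ⇒ (d), use Lemma 3 and the chart of §3 to embed $R$ in a polynomial ring, with extra variables recording $\hat\lambda$. By §4, its initial algebra is $\mathbb C[S]=\mathbb C[\mathcal C\cap M]$, which is finitely generated and normal. A graded subalgebra with finitely generated initial algebra degenerates flatly to that initial algebra, compatibly with the grading [CHV]. ∎

We now glue as in [HJ]. Let $G=Sp_{2n}$, and let $\Xi$ be a connected trivalent graph with first Betti number $g$ and $m$ leaves. Place a copy of $\mathcal C$ at each trivalent vertex, attaching the weights $\lambda,\mu,\nu^*$ to its three half-edges. Let $\mathcal C_\Xi$ be the cone of tuples that have a common level and dual weights on the two halves of every inner edge.

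**Corollary 10.** *The genus $g$ Verlinde number of $Sp_{2n}$, at level $k$ with $m$ given weights, is the number of lattice points of $\mathcal C_\Xi$ having that level and those leaf weights. The Cox ring of the stack of quasi-parabolic $Sp_{2n}$-bundles on a smooth $m$-pointed curve of genus $g$ admits a sequence of flat graded degenerations to the normal toric algebra of $\mathcal C_\Xi$. In particular, each parabolic moduli space, being the Proj of the subalgebra along a ray, degenerates to a normal toric variety.*

*Proof.* The count follows from (2), §4 and the factorization rule [TUY].

By [M1, Theorem 1.1], the Cox ring degenerates to the subalgebra of $\bigotimes_v R$ formed by the graded pieces with a common level and dual weights along the inner edges. The leading exponents of a tensor product are the tuples of leading exponents. So the initial algebra of this subalgebra is the algebra of the lattice points of $\mathcal C_\Xi$, and [CHV] applies again. All these degenerations preserve the level and the leaf weights, so they restrict to each ray. ∎

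Theorem 2 shows that this route through the three-pointed sphere is unavailable outside types A and C. It does not exclude non-normal degenerations, or other toric degenerations of individual moduli spaces.

## References

[B] A. Beauville, *Conformal blocks, fusion rules and the Verlinde formula*, arXiv:alg-geom/9405001.

[BCM] L. Bégin, C. Cummins, P. Mathieu, *Generating-function method for fusion rules*, J. Math. Phys. 41 (2000); arXiv:math-ph/0005002.

[BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.

[BZ] A. Berenstein, A. Zelevinsky, *Tensor product multiplicities, canonical bases and totally positive varieties*, Invent. Math. 143 (2001).

[CHV] A. Conca, J. Herzog, G. Valla, *Sagbi bases with applications to blow-up algebras*, J. Reine Angew. Math. 474 (1996).

[DST] R. Datta, K. Schwede, K. Tucker, *Finite generation of split F-regular monoid algebras*, arXiv:2402.16974.

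[F] J. Fei, *Three-point conformal blocks in type A via theta bases and Laurent phenomenon algebras*, arXiv:2612.05264.

[FT] Q. François, P. Tarrago, *Positive formula for the product of conjugacy classes on the unitary group*, arXiv:2405.06723.

[FZ] S. Fomin, A. Zelevinsky, *Double Bruhat cells and total positivity*, J. Amer. Math. Soc. 12 (1999).

[HJ] J. Hurtubise, L. Jeffrey, *Representations with weighted frames and framed parabolic bundles*, Canad. J. Math. 52 (2000).

[Ka] K. Kaveh, *Crystal bases and Newton–Okounkov bodies*, Duke Math. J. 164 (2015).

[Kh] A. Khovanskii, *Newton polyhedron, Hilbert polynomial, and sums of finite sets*, Funct. Anal. Appl. 26 (1992).

[KMSW] A. N. Kirillov, P. Mathieu, D. Sénéchal, M. Walton, *Can fusion coefficients be calculated from the depth rule?*, Nucl. Phys. B 391 (1993).

[L] P. Littelmann, *Cones, crystals, and patterns*, Transform. Groups 3 (1998).

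[M1] C. Manon, *The algebra of conformal blocks*, arXiv:0910.0577.

[M2] C. Manon, *The algebra of $SL_3(\mathbb C)$ conformal blocks*, arXiv:1206.2535.

[PRV] K. R. Parthasarathy, R. Ranga Rao, V. S. Varadarajan, *Representations of complex semi-simple Lie groups and Lie algebras*, Ann. of Math. 85 (1967).

[R] R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.

[TUY] A. Tsuchiya, K. Ueno, Y. Yamada, *Conformal field theory on universal family of stable curves with gauge symmetries*, Adv. Stud. Pure Math. 19 (1989).
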